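\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\la}{\lessapprox}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ua}{u^{\rm ap}}
\newcommand{\Ea}{E^{\rm ap}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Non-uniqueness for subcritical gBO]{Non-uniqueness in the energy space for the $L^2$-subcritical generalized Benjamin--Ono equation}
\author{Claude}
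\date{Autonomous unpublished manuscript}
\keywords{Benjamin--Ono equation, non-uniqueness, energy space}
\subjclass{Primary: 35Q53. Secondary: 35A02}

\begin{abstract}
We show that the generalized Benjamin--Ono equation on the line with power $1<p<3$, $p\ne2$, is ill-posed in the energy space $H^{1/2}$, for both signs of the nonlinearity. For every $1/2\le s<1/(p-1)$ there are arbitrarily small data in $H^s$ with infinitely many solutions in $C([0,1]\colon H^s)$. These solutions are positive and classical, and they conserve mass and energy. The range of powers is optimal: for non-integer $p>1$, the small data problem is well-posed in $H^{1/2}$ if and only if $p>3$.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the initial value problem (IVP) for the generalized Benjamin--Ono equation
\begin{equation}\label{gbo}
\begin{cases}
\partial_tu+\mathcal H\partial_x^2u+\partial_xf(u)=0, & x\in\R,\ t>0,\\
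u(0,x)=u_0(x).
\end{cases}
\end{equation}
Here $u$ is real, $\mathcal H$ is the Hilbert transform, and $f(u)=\pm|u|^{p-1}u$ or $f(u)=\pm|u|^p$, with $p>1$.

The choice $f(u)=u^2$ gives the model of Benjamin \cite{Ben} and Ono \cite{Ono} for internal waves in deep water. For every $p$ the flow formally preserves the mass and the energy
\[
M(u)=\int u^2\,dx,\qquad E(u)=\int\Big(\tfrac12\big||\partial_x|^{1/2}u\big|^2+\mathcal F(u)\Big)dx,\qquad \mathcal F(u)=\int_0^uf .
\]
The scaling index is $\frac12-\frac1{p-1}$, so the equation is $L^2$-subcritical when $p<3$. In this range $M$ and $E$ control the $H^{1/2}$ norm, and global weak solutions of finite energy go back to Ginibre and Velo \cite{GV}. It is also the range in which solitary waves satisfy the stability criterion of Bona, Souganidis and Strauss \cite{BSS}. The basic question is whether finite energy solutions are unique.

Much is known for integer powers. For $f=u^2$, global well-posedness was proved by Tao \cite{Tao} in $H^1$, by Ionescu and Kenig \cite{IK} in $L^2$, and by Killip, Laurens and Vi\c san \cite{KLV} in $H^s$, $s>-1/2$. Burq and Planchon \cite{BP2} showed that weak solutions in $L^\infty_tH^{1/2}$ are unique. Local well-posedness in $H^{1/2}$ is due to Kenig and Takaoka \cite{KT} for $f=\pm u^3$, and it holds for all higher integer powers; see Vento \cite{Ve} and the earlier works \cite{KPV3,MR}. Molinet and Tanaka \cite{MT} treat analytic $f$ in $H^s$, $s\ge3/4$. The negative results in \cite{BL,MST,KoT} concern the smoothness or uniform continuity of the flow map.

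For non-integer powers and stronger dispersion, Kenig, Martel and Robbiano \cite{KMR} proved well-posedness in the energy space for an $L^2$-critical family. For \eqref{gbo} itself, to our knowledge, uniqueness in $H^{1/2}$ had been neither proved nor disproved for any subcritical power other than $p=2$. Our main result is that it fails for all of them.

\begin{theorem}\label{main}
Let $1<p<3$, $p\neq2$, and $\frac12\le s<\frac1{p-1}$. There are data $u_0\in H^s(\R)$ of arbitrarily small norm for which the IVP \eqref{gbo} has infinitely many solutions in $C([0,1]\colon H^s(\R))$. These solutions are positive and classical, and they conserve $M$ and $E$. There are times $t_n\downarrow0$ at which any two of them differ.
\end{theorem}

The data consist of a positive background and wave packets of frequencies $N_n\to\infty$, placed very far apart. The envelope of each packet obeys a nonlinear Schr\"odinger equation whose cubic coefficient is proportional to $f'''$ of the background. When $p<3$ this coefficient is large where the background is small. By placing dips in the background, we make the $n$-th packet unstable during a short time interval $I_n$, with $I_{n+1}$ earlier than $I_n$. A perturbation of packet $n+1$ reaches packet $n$ through the $x^{-4}$ tail created by $\mathcal H$. This loses a power of $N_n$, while the instability gains $e^{c(\log N_n)^2}$. Hence a perturbation which vanishes at $t=0$ can arrive from $n=\infty$.

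Several ingredients have precedents. Schr\"odinger envelopes were used to prove ill-posedness by Christ, Colliander and Tao \cite{CCT}, and the action of a long wave on a short Benjamin--Ono wave by Koch and Tzvetkov \cite{KoT}. In fluid mechanics, non-uniqueness was derived from instability in \cite{Vi,ABC}, and from a cascade through lacunary frequencies by Coiculescu and Palasek \cite{CP}. See \cite{GMPR} for non-uniqueness of rough periodic solutions of generalized KdV equations. Keeping the solution above an algebraic weight, in order to avoid the singularity of $f$, is an idea of Cazenave and Naumkin \cite{CN}; see also \cite{LMP}. The algebraic tails go back to Iorio \cite{Io}. We also use approximate solutions of high order, as in \cite{Gr}, and a modified energy, as in \cite{HITW}.

Requiring the solutions to lie in an auxiliary space does not restore well-posedness.

\begin{corollary}\label{cor}
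Let $p,s$ be as in Theorem \ref{main} and let $T>0$. Suppose that a map assigns to each $u_0$ in a neighbourhood of $0$ in $H^s$ a mass-conserving solution of \eqref{gbo} in $C([0,T]\colon H^{1/2})$. Then this map is not continuous, even with values in the distributions on $(0,T)\times\R$.
\end{corollary}

The range of $p$ cannot be enlarged. For $u^2$ and $u^3$ this follows from the results quoted above. For $p>3$, the contraction argument of \cite{KPV3,MR} applies to real powers.

\begin{proposition}\label{wp}
Let $p>3$. There is a Banach space $Y\subset C([0,1]\colon H^{1/2})$ such that, for $u_0$ small in $H^{1/2}$, the IVP \eqref{gbo} has a unique small solution in $Y$. The map $u_0\mapsto u$ is Lipschitz.
\end{proposition}

\begin{remark}
The exponent $1/(p-1)$ tends to infinity as $p\downarrow1$. For the Schamel power $p=3/2$, uniqueness fails in $H^s$ for all $s<2$. We do not prove that $1/(p-1)$ is the exact threshold in $s$.
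\end{remark}

\subsection*{Organization}
Section 2 contains notation and linear estimates. Section 3 studies the envelope of one packet. In Section 4 we build an approximate solution and analyze the linearized equation. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 5, and Proposition \ref{wp} in Section 6.

\section{Preliminaries}

\subsection{Notation and parameters}
Let $\D=\mathcal H\partial_x^2$, whose symbol is $i\xi|\xi|$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(\R)$, and we put $k=p-1$. Until Section 6, $p$ is as in Theorem \ref{main}, and we may assume $s>1/2$. Fix $s_1\in(s,1/k)$, $\gamma\in(\frac12,\min(1,\frac1k))$, an integer $m\ge10+2/k$, and $\delta>0$ with
\[
100m\delta\le1,\qquad s_1+\delta<1/k,\qquad(1+2\delta)\gamma<1/k .
\]
Then choose $P$ large, and finally $N_1$ large. Set $N_{n+1}=N_n^4$, $\ell_n=\log N_n$, and
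\begin{gather*}
x_n=N_n^P,\quad L_n=N_n^\delta,\quad\beta_n=L_n^{-1/20},\quad\kappa_n=\ell_n^4,\quad\lambda_n=\ell_n^7,\quad\eps_n=(\lambda_n/N_n)^{1/k},\\
t_n=3/\ell_n,\quad I_n=[2/\ell_n,t_n],\quad y_n=x-x_n-2N_nt,\quad\theta_n=N_nx-N_n^2t .
\end{gather*}
The index $n$ is often omitted. Time runs over $[0,1]$, and \emph{packet $n$} is the region $|y_n|\le4L_n$. We work with $J$ packets and let $J\to\infty$ at the end. The local frequency $\N(x)$ is a smooth nondecreasing function, constant on each side of $[x_1,x_J]$, with $\N\sim x^{1/P}$ and $|\N^{(i)}|\lesssim\N x^{-i}$ on that interval.

Constants never depend on $n$, $J$ or $N_1$, unless indicated. We write $X\la Y$, or $X=\tO(Y)$, if $|X|\le C\ell_n^CY$. In pointwise bounds on the whole line, $\ell_n$ is replaced by $\log\N(x)$. We write $\mathcal O(Y)$ for a function of $(t,y)$, supported in $|y|\le2L$, which is $\tO(Y)$ together with each of its derivatives.

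Fix even functions $\chi\in C_c^\infty(-2,2)$ and $\eta\in C_c^\infty(-1,1)$ with values in $[0,1]$, such that $\chi=1$ on $[-1,1]$ and $\int\eta=1$.

\subsection{Linear estimates}
A smooth weight $W>0$ is \emph{admissible} if $|W^{(i)}|\lesssim_i W/\N$ for $i\ge1$ and $W(x)\lesssim\langle x-x'\rangle^{2-\gamma k/8}W(x')$.

\begin{lemma}\label{conj}
Let $W$ be admissible and $g=-W'/W$. Then $W\D W^{-1}-\D-2g|\partial_x|$ is bounded on $L^2$, and $\|g|\partial_x|z\|\lesssim\|gz_x\|+\|z\|$. If $g\ge0$, then $\langle g|\partial_x|z,z\rangle\ge-C\|z\|^2$ for real $z$.
\end{lemma}

\begin{proof}
The kernels of $\D$ and $|\partial_x|$ are $\frac2\pi(x-x')^{-3}$ and $-\frac1\pi(x-x')^{-2}$. Schur's test handles $|x-x'|\ge1$. Near the diagonal,
\[
W(x)/W(x')=1-g(x)(x-x')+c(x)(x-x')^2+O(|x-x'|^3)
\]
with $c$ bounded. The last two terms give a truncated Hilbert transform and a bounded kernel. The other claims follow from Calder\'on's bound for $[g,\mathcal H]\partial_x$ and the sharp G\aa rding inequality.
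\end{proof}

\begin{lemma}\label{kernel}
For $x\le-1$ and $0\le t\le1$, the kernel $\mathcal U(t,x)$ of $e^{-t\D}$ satisfies $|\partial_x^i\mathcal U|\lesssim|x|^{-3-i}$ and $\partial_x\mathcal U=\frac{6t}{\pi x^4}+O(x^{-8})$.
\end{lemma}

\begin{proof}
Rotating the contour to the negative imaginary axis gives
\[
\mathcal U=\frac1\pi\Re\int_0^\infty e^{ix\xi-it\xi^2}d\xi=\frac1\pi\int_0^\infty e^{x\zeta}\sin(t\zeta^2)\,d\zeta .
\]
Now expand the sine.
\end{proof}

\section{The envelope equation}

In this section $n$ is fixed. For $0\le\rho\le2$ and large $B$, let
\[
\Phi(\rho,B)=\frac1{2\pi}\int_0^{2\pi}\mathcal F(B+2\sqrt\rho\cos\theta)\,d\theta=\sum_{j\ge0}\frac{\mathcal F^{(2j)}(B)}{(j!)^2}\rho^j .
\]
The coefficient of $e^{i\theta}$ in $f(B+2\Re(Ae^{i\theta}))$ is $\Phi_\rho(|A|^2,B)A$. Up to factors $1+O(B^{-2})$, both $\Phi_{\rho\rho}$ and $\partial_\rho(\rho\Phi_{\rho\rho})$ equal $\frac12f'''(B)$, and $\Phi_{\rho\rho B}$ equals $\frac12f^{(4)}(B)$. By our hypothesis on $p$, neither $f'''(B)$ nor $f^{(4)}(B)$ vanishes, and $|f'''(B)|$ decreases to $0$. Let $\iota$ be the sign of $f'''(B)$.

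\subsection{A parametric resonance}
Define $\varphi(t)$ and $\mu(t)$ by $\varphi(0)=0$ and
\[
\dot\varphi=\kappa^2+2\mu\cos^2\varphi,\qquad
\mu=\iota\Big(1+\ell^6\sum_{2.2\ell^7\le j\pi\le2.8\ell^7}\eta\big(\ell^3(\varphi-\iota\tfrac\pi4-j\pi)\big)\Big).
\]
Since $\dot\varphi=\ell^8+O(\ell^6)$, there are $\sim\ell^7$ identical, equally spaced pulses, all inside $I$. Each contributes $\sim\ell^{-5}$ to $\int|\mu|$. Also $\mu\sin2\varphi=|\mu|+O(1)$. Thus $R(t)=\exp\int_0^t\mu\sin2\varphi$ and $G=R(1)$ satisfy
\begin{equation}\label{R}
R(t)/R(\tau)\sim\exp\int_\tau^t|\mu|,\qquad\log G\sim\ell^2 .
\end{equation}
Define $B(t)\gg1$ by $\lambda\Phi_{\rho\rho}(1,B)=\mu$. Then $B$ and its derivatives are $\tO(1)$. Outside $I$, $B$ equals its maximum $B^*$, and we extend it to $\R$ by this value. For $0\le\rho\le1$ put $\mu_\rho=\lambda\rho\Phi_{\rho\rho}(\rho,B)$, so that $|\mu_\rho|\le|\mu|$, and consider
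\begin{equation}\label{ode}
\dot z+i\xi^2z+2i\mu_\rho\Re z=F .
\end{equation}

Let $(\xi,\rho,F)=(\kappa,1,0)$. Then $z_+=Re^{-i\varphi}$ is a solution, and $\Im(\bar z_1z_2)$ is constant for any two solutions. Let $z_-$ be the solution with $z_-(1)=ie^{-i\varphi(1)}/G$. It has the form $z_-=e^{-i\varphi}(\zeta+i/R)$, where $\zeta$ is real, $\zeta(1)=0$, and $(\zeta/R)'=O(|\mu|R^{-2})$. Hence
\begin{equation}\label{zm}
\Im(\bar z_+z_-)=1,\qquad1/R\le|z_-|\la1/R .
\end{equation}
Put $z_*=z_-+z_+/G$, so that $|z_*|\la1$.

If no initial condition is imposed, \eqref{ode} can be solved without losing the factor $G$.

\begin{lemma}\label{inv}
For $\xi\in\R$ and $0\le\rho\le1$, the solution of \eqref{ode} of least $L^2(0,1)$ norm satisfies $\sup|z|\la\|F\|_{L^2(0,1)}$.
\end{lemma}

\begin{proof}
Split $[0,1]$ into an initial interval, $O(\ell^7)$ periods of $B$, and a final interval. On each of them $\int|\mu_\rho|\lesssim1$, so the flow and its inverse are bounded. The values at the ends of the periods obey $z_{j+1}=\mathbf Mz_j+F_j$ in $\R^2$, with $\mathbf M$ bounded. Triangularize $\mathbf M$ unitarily over $\mathbb C$. Solve the two scalar recursions in turn, forwards if the eigenvalue has modulus at most $1$ and backwards otherwise. Taking the real part gives one solution with the stated bound. The minimal solution has no larger $L^2$ norm, and $\big|\frac d{dt}|z|\big|\la|z|+|F|$.
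\end{proof}

\subsection{The envelope and its linearization}
Here $\chi$ and $\eta$ are evaluated at $y/L$, and $\Theta=\lambda\int_0^t\Phi_\rho(\chi^2,B)$.

\begin{lemma}\label{env}
There is a function $A=e^{-i\Theta}(\chi+\beta\eta z_*\cos\kappa y)+\mathcal O(\beta^2)$ such that
\[
A_t-iA_{yy}+i\lambda\Phi_\rho(|A|^2,B)A=\mathcal O(N^{-2}).
\]
\end{lemma}

\begin{proof}
Take $A=e^{-i\Theta}(\chi+\sum_{1\le j\le40/\delta}\beta^j\zeta_j)$, where $\zeta_1=\eta z_*\cos\kappa y$ and each $\zeta_j$ is a trigonometric polynomial in $\kappa y$ with coefficients depending on $(t,y/L)$. Expand the equation in powers of $\beta$, using $1/L=\beta^{20}$. The coefficients of $\cos l\kappa y$ and $\sin l\kappa y$ in $\zeta_j$ must solve \eqref{ode} with $\xi=l\kappa$, $\rho=\chi^2$, and a source determined by the earlier terms.

For $l\ne0$ the source is supported in $\operatorname{supp}\eta$, where $\rho=1$, and we apply the linear operator of Lemma \ref{inv}. For $l=0$ we integrate from $t=0$, first the real part and then the imaginary part. All coefficients and their derivatives are $\tO(1)$. Taylor's formula bounds the remainder.
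\end{proof}

Unless other arguments are shown, $\Phi$ is now evaluated at $(|A|^2,B)$. Let
\[
\A Z=Z_t-iZ_{yy}+i\lambda\Phi_\rho Z+2i\lambda\Phi_{\rho\rho}\Re(\bar AZ)A .
\]
We have
\begin{equation}\label{c2}
\lambda|A|^2|\Phi_{\rho\rho}|\le|\mu|+1 .
\end{equation}
Thus $\A Z=0$ implies $\frac d{dt}\|Z\|\le(|\mu|+1)\|Z\|$. By \eqref{R} and induction on $j$, the propagator from $\tau$ to $t\ge\tau$ has norm $\la R(t)/R(\tau)$ on $H^j$.

\begin{lemma}\label{param}
There is a real-linear map $F\mapsto Z$, from functions supported in $|y|\le3L$ to functions supported in $|y|\le4L$, such that
\[
\|Z\|_{L^\infty H^j}\la\|F\|_{L^2H^j},\qquad
\|\A Z-F\|_{L^\infty H^j}\la\beta\|F\|_{L^2H^j}+L^{-1/2}\|F\|_{L^2H^{j+1}} .
\]
\end{lemma}

\begin{proof}
Take a smooth partition $\sum\psi_l^2=1$ at scale $L^{1/2}$, and let $\rho_l$ be a value of $\chi^2$ on $\operatorname{supp}\psi_l$. By Lemma \ref{inv} and Plancherel's theorem, applied to the real system for $(\Re\zeta_l,\Im\zeta_l)$, we solve
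\[
\partial_t\zeta_l-i\partial_y^2\zeta_l+2i\mu_{\rho_l}\Re\zeta_l=\psi_le^{i\Theta}F,\qquad\|\zeta_l\|_{L^\infty H^j}\la\|\psi_lF\|_{L^2H^j}.
\]
Put $Z=e^{-i\Theta}\sum\psi_l\zeta_l$. The errors come from $A-e^{-i\Theta}\chi=\mathcal O(\beta)$, from $\chi^2-\rho_l=O(L^{-1/2})$ on $\operatorname{supp}\psi_l$, and from derivatives falling on $e^{-i\Theta}\psi_l$. Sum their squares over $l$.
\end{proof}

Next we describe how the packet responds to a shift $h(t)$ of its background, and how this response changes $\int f(u)\,dx$. Set
\[
\nu=\Phi_{\rho\rho B}(1,B),\qquad\omega=|\nu|(\Re z_+/G)^2,\qquad h_n(t)=\int_0^t(t-\tau)\,\omega_{n+1}(\tau)\,d\tau .
\]

\begin{lemma}\label{amp}
There are a number $\varsigma>0$ with $\varsigma+1/\varsigma\la1$, and a function $Z$ supported in $|y|\le4L$ with $Z(0)=0$, such that
\begin{enumerate}
\item[(i)] $\|Z\|_{H^j}+\|Z_t\|_{H^j}\la L^{1/2}R$ and $\|\A Z+i\lambda h\Phi_{\rho B}A\|\la R$;
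\item[(ii)] $\|Z(t_n)\|\ge\beta^2L^{1/2}G$;
\item[(iii)] $2\int\Phi_{\rho B}\Re(\bar AZ)\,dy=\beta^2LG\big(\varsigma\,\omega(t)+\tO(\beta)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve $\A Z=-i\lambda h\Phi_{\rho B}A$ with $Z(0)=0$, and multiply the solution by $\chi(y/2L)$. This gives (i). By Lemma \ref{env},
\begin{equation}\label{exp}
\Phi_{\rho B}=\Phi_{\rho B}(\chi^2,B)+2\beta\nu\eta\Re z_*\cos\kappa y+\mathcal O(\beta^2).
\end{equation}
Let $z$ solve \eqref{ode} with $(\xi,\rho)=(\kappa,1)$, $F=-2i\lambda h\nu\Re z_*$ and $z(0)=0$. Writing $z=c_+z_++c_-z_-$, we find from \eqref{zm} that $\dot c_\pm=\pm2\lambda h\nu\Re z_*\Re z_\mp$. Therefore
\[
z=c\,z_++\tO(1),\qquad c=2\lambda\int_0^1h\nu(\Re z_-)^2dt .
\]
We claim that $1\la|c|\la1$. The function $\nu$ has a fixed sign, $1\la|\nu|\la1$, and $h\ge0$. After time $t_{n+1}=3/(4\ell)$ we have $\omega_{n+1}\sim|\nu_{n+1}|\cos^2\varphi_{n+1}$, so $1\la h$ on $[1/\ell,2/\ell]$. On that interval $|z_-|\gtrsim1$, and $z_-$ rotates with angular speed $\kappa^2+O(1)$. This proves the claim.

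By \eqref{exp} and the bound for the propagator,
\begin{equation}\label{Z}
Z=-i\lambda A\int_0^th\,\Phi_{\rho B}(\chi^2,B)\,d\tau+\beta e^{-i\Theta}\eta z\cos\kappa y+\tO_{L^2}(\beta^2L^{1/2}R).
\end{equation}
Indeed, the two explicit terms solve the equation up to an error of the indicated size. This implies (ii).

For (iii), insert \eqref{exp}. The equations for $A$ and $Z$ give
\[
\partial_t\Re(\bar AZ)=\partial_y\Re(i\bar AZ_y-i\bar A_yZ)+\tO(N^{-2}|Z|).
\]
Test this against $\Phi_{\rho B}(\chi^2,B(t))$, with $t$ frozen, and integrate over $[0,t]$. It follows that the first term of \eqref{exp} contributes $\tO(G)$. In the other terms use \eqref{Z}, whose first term drops out of $\Re(\bar AZ)$. The result is
\[
2\beta^2L\|\eta\|^2\,\nu\Re z_*\Re z+\tO(\beta^3LG),
\]
where $\|\eta\|$ is the norm of the unscaled function. Since $\nu\Re z_*\Re z=|c|G\omega+\tO(1)$, we obtain (iii) with $\varsigma=2\|\eta\|^2|c|$.
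\end{proof}

\section{The linearized problem}

\subsection{The approximate solution}
Let $\mathsf b>0$ be smooth, equal to $1$ on $[-1,1]$ and to $|x|^{-\gamma}$ for $|x|\ge2$. Define the background $b$ by
\[
\varpi_n=\eps_nB_n^*\,\mathsf b\Big(\frac{x-x_n}{N_n^{1+2\delta}}\Big),\qquad\varpi=\sum_{n\le J}\varpi_n,\qquad
b=\varpi+\sum_{n\le J}\eps_n\Big[B_n\Big(\frac{x-x_n}{2N_n}\Big)-B_n^*\Big].
\]
Since $(1+2\delta)\gamma<1/k$, the terms $\varpi_n$ with $|x-x_n|\ge x_n/2$ add up to $O((x_1+|x|)^{-\gamma})$. Hence $b\le\varpi\la b\la\N^{-1/k}$. On packet $n$, $b=\eps(B(t)+\tO(L/N))$, and the derivatives of $b$ are $\tO(\eps/N)$. With $d_n=N_n+|x-x_n|\gtrsim\N$, we also have
\begin{equation}\label{b}
|\partial^{j+1}b|\lesssim\varpi\sum_n\ell_n^Cd_n^{-1},\qquad|\partial^j\D b|\lesssim\varpi\sum_n\ell_n^Cd_n^{-2}\qquad(j\ge0).
\end{equation}

Admissible weights $W_0,\dots,W_{\bar m}$ form a \emph{chain} if $W_{j+1}\lesssim\N^{-1-\delta}W_j$ and if, for each $j$, either $W_j$ is nonincreasing, or $j<\bar m$ and $|W_j'|\lesssim W_{j+1}$. The associated norm is $\sum_j\|W_j\partial^jw\|$. Let $X$ be the space given by
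\[
W_j=\N^{\frac34-j(1+\delta)}/\varpi\quad(j<m),\qquad W_m=\N^{\frac34+\frac1k-\delta-m(1+\delta)} .
\]
To see that this is a chain, put $\hat d_n=N_n^{1+2\delta}+|x-x_n|$, so that $|\varpi_n'|\lesssim\varpi_n/\hat d_n$. Considering $|x-x_n|\le x_n/2$ and its complement separately, we get $\hat d_n\gtrsim\N^{1+2\delta}$ and $\varpi_n\hat d_n\gtrsim\N^{1+2\delta-1/k}$. Thus
\[
|(1/\varpi)'|\lesssim\N^{-1-2\delta}\min(1/\varpi,\N^{1/k}).
\]
The same bound holds for $\N'/(\N\varpi)$, because $P$ is large. This gives $|W_j'|\lesssim W_{j+1}$.

For $i=0,1,2$, let $X_i$ be given by the chain $\N^{i\delta/2}W_j$. Sobolev's inequality on unit intervals yields
\begin{equation}\label{sob}
|\partial^jw|\lesssim b\,\N^{j-\frac15-\frac{i\delta}2}\|w\|_{X_i}\qquad(j\le m-2).
\end{equation}
Errors generated by packet $n$ are measured by $\|e\|_{(n)}=\sum_{j\le m}N^{-j}\|\langle y/N\rangle\partial_x^je\|$. Since $\gamma<1$ and $P$ is large,
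\begin{equation}\label{loc}
\|e\|_{X_i}\lesssim N^{i\delta/2}W_0(x_n)\|e\|_{(n)},\qquad W_0(x_n)\lesssim N^{3/4}/\eps .
\end{equation}

If $c(t,y)$ is supported in the packet and $j\ge1$, then
\[
(\partial_t+\D)(ce^{ij\theta})=\big[c_t-ic_{yy}+2(j-1)Nc_y+ij(j-1)N^2c\big]e^{ij\theta}+e
\]
with $\|e\|_{(n)}\lesssim N^{-1}\|c\|_{H^{m+3}}$, because $\D+i\partial_x^2$ has the $C^1$ symbol $-2i\xi^21_{\xi<0}$. For a real profile $\Psi=\sum_{j\ne0}\Psi_j(t,y)e^{ij\theta}$, define
\[
\mathcal V[Z,\Psi]=2\Re\Big(Ze^{i\theta}+\sum_{j\ge2}\frac{i\Psi_je^{ij\theta}}{j(j-1)N^2}\Big).
\]
Then $(\partial_t+\D)\mathcal V+\Psi=2\Re[(Z_t-iZ_{yy}+\Psi_1)e^{i\theta}]+e$, where
\[
\|e\|_{(n)}\lesssim N^{-1}\Big(\|Z\|_{H^{m+3}}+\sum_{j\ge2}j^m\big(\|\Psi_j\|_{H^{m+3}}+\|\partial_t\Psi_j\|_{H^m}\big)\Big).
\]
With $v=B(t)+2\Re(Ae^{i\theta})$, set
\[
\ua=b+\sum_{n\le J}\eps_n\mathcal V_n[A,\lambda\partial_\theta f(v)],\qquad a_0=f'(\ua),\qquad\Sigma_n=\lambda\partial_\theta f'(v).
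\]
Then $\frac34b\le\ua\le\frac54b$ and $|\partial^j\ua|\la b\N^j$.

The error $\Ea=(\partial_t+\D)\ua+f(\ua)_x$ is the sum of $\D b+f(b)_x$ and one term for each packet. By Lemma \ref{env} and the identity $N\eps^k=\lambda$, the $n$-th term has $(n)$-norm $\la\eps L^2/N$. So \eqref{b} and \eqref{loc} give
\begin{equation}\label{err}
\|\Ea\|_{L^\infty X_2}\lesssim N_1^{-1/5}.
\end{equation}

Likewise, let $\W_n[Z,h]=\mathcal V_n\big[Z,\lambda\partial_\theta\big(f'(v)(h+2\Re(Ze^{i\theta}))\big)\big]$. This function is supported in the packet if $Z$ is, and
\begin{equation}\label{lift}
\begin{gathered}
(\partial_t+\D)\W+(a_0\W)_x+h\Sigma=2\Re\big[(\A Z+i\lambda h\Phi_{\rho B}A)e^{i\theta}\big]+e,\\
\|e\|_{(n)}\la L^2N^{-1}\big(\|Z\|_{H^{m+3}}+\|Z_t\|_{H^m}+|h|+|h'|\big).
\end{gathered}
\end{equation}

\subsection{A normal form}
Write $-\frac12\Sigma=\sum_{j\neq0}c_je^{ij\theta}$. Then $c_j=\mathcal O(|j|^{-10})$ and $c_2=-i\lambda\Phi_{\rho\rho}A^2$. Let $\Pi$ be the convolution with $L^{2/5}\eta(L^{2/5}\cdot)$. For real $z$ define
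\[
K_nz=2\Re\big[e^{i\theta}\Pi\big(c_2\Pi(e^{i\theta}z)\big)\big].
\]
This operator is symmetric, and its kernel is supported in packet $n$ in both variables. Since $|\hat z|$ is even, $2\|\Pi(e^{i\theta}z)\|^2\le(1+N^{-1})\|z\|^2$. By \eqref{c2},
\begin{equation}\label{K}
\|K_n\|\le|\mu_n|+2 .
\end{equation}
The next lemma removes the rest of $\Sigma$ from the energy identity.

\begin{lemma}\label{nf}
There are real symmetric operators $Q_n(t)$ such that, in operator norm,
\begin{gather*}
\|\partial_tQ_n+[\D,Q_n]+\tfrac12\Sigma_n+K_n\|+\|Q_n\|+N^{-1}\|\partial_xQ_n\|\le L^{-1/4},\\
\|yQ_n\|+\|y\partial_xQ_n\|\le N^3 .
\end{gather*}
\end{lemma}

\begin{proof}
Use the variables $(t,y)$, in which $\theta=Ny+N^2t+Nx_n$. The $j$-th harmonic of $-\frac12\Sigma-K$ sends frequency $-\xi_2$ to frequency $\xi_1$, with kernel a constant multiple of
\[
e^{ijN^2t}\,\hat c_j(t,\xi_0)\,\mathsf p_j,\qquad\xi_0=\xi_1+\xi_2-jN .
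\]
Here $\mathsf p_{\pm2}=1-\prod_{l=1,2}\hat\eta(L^{-2/5}(\xi_l\mp N))$, and $\mathsf p_j=1$ otherwise. Apart from differentiating $c_j$ in time, the operation $\partial_t+[\D,\cdot]$ multiplies this kernel by $i\Omega_j$, where
\[
\Omega_j=\xi_1|\xi_1|+\xi_2|\xi_2|-jN^2-2N\xi_0 .
\]
Define $Q_n$ by multiplying the kernel by $\chi(N^{-1/4}\xi_0)/(1+i\Omega_j)$ and summing over $j$. The first operator in the statement then has three parts: $-Q_n$, the analogue of $Q_n$ with $\partial_tc_j$ in place of $c_j$, and a part where $|\xi_0|\ge N^{1/4}$, which has norm $O(N^{-1})$. So it suffices to bound $Q_n$ and $N^{-1}\partial_xQ_n$.

To locate the zeros of $\Omega_j$ we may assume $j\ge1$ and $\xi_1\ge\xi_2$. With $\Xi=jN+\xi_0$, the sum $\xi_1|\xi_1|+\xi_2|\xi_2|$ equals $\Xi^2+2\Xi|\xi_2|$ if $\xi_2\le0$, and $\Xi^2-2\xi_1\xi_2\ge\Xi^2/2$ if $\xi_2\ge0$. This leaves three cases.
\begin{enumerate}
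\item If $j=2$ and $\xi_2\ge0$, then $\Omega_2=(\xi_1-N)^2+(\xi_2-N)^2$. Hence $|\mathsf p_2|\lesssim L^{-4/5}\Omega_2$, and $|\xi_1|+|\xi_2|\lesssim N$.
\item If $j=1$ and $|\xi_2|\le N^{-1/4}$, then $|\xi_1|\lesssim N$. This part has Hilbert--Schmidt norm $\lesssim N^{-1/8}\|c_1\|$.
\item In all other cases, $|\Omega_j|\gtrsim N^{-1/4}(N+|\xi_1|+|\xi_2|)$.
\end{enumerate}
In cases (1) and (3) use Schur's test and $\|\hat c_j\|_{L^1}\la L^{1/2}|j|^{-10}$. The total is $\la L^{-3/10}$.

Multiplication by $y$ differentiates the kernel in $\xi_1$. In all cases $|\partial_{\xi_1}\Omega_j|\lesssim N+|\xi_1|\lesssim N|1+i\Omega_j|$, so Schur's test gives the last bound.
\end{proof}

Let $Q$ be the sum of any set of the $Q_n$. Treating $|y_n|\le x_n/2$ and $|y_n|>x_n/2$ separately, we obtain
\begin{equation}\label{Q}
\|\N^{\delta/8}Qz\|+\|\N^{\delta/8-1}\partial_xQz\|\lesssim\|z\| .
\end{equation}

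\subsection{An a priori bound}
Let $r,\tilde r$ lie in the unit ball of $L^\infty([0,1]\colon X)$. We consider two types of operators $\partial_t+\D+a\partial_x+q$, each with a set $\mathcal S$ of packets.

\emph{Type I} is the operator $\LL_r$ with
\[
a=f'(\ua+r),\qquad q=\ua_x\int_0^1f''(\ua+\tau r)\,d\tau,\qquad\mathcal S=\{1,\dots,J\}.
\]
It satisfies $(\partial_t+\D)u+f(u)_x=\LL_rr+\Ea$ for $u=\ua+r$.

\emph{Type II} has $q=a_x$. Put $\bar a=\int_0^1f'(\ua+(1-\tau)r+\tau\tilde r)\,d\tau$. The operator $\LL$ has $a=\bar a$ and $\mathcal S=\{1,\dots,J\}$. For $n<J$, the operator $\LL^\flat$ has $a=\chi^\flat\bar a$ and $\mathcal S=\{n+1,\dots,J\}$. Here $\chi^\flat$ is a fixed smooth function of $x/x_{n+1}$, equal to $0$ below $0.4$ and to $1$ above $0.5$.

Apply the chain rule, and use \eqref{sob} for every factor of $r$ except the one of highest order. For type I and $i\le m$ this gives
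\begin{equation}\label{coef}
\N|\partial^i(a-a_0)|+|\partial^i(q-\partial_xa_0)|\la\sum_{l\le i}\N^{i-l}|\partial^lr|/b .
\end{equation}
The right side is $\lesssim\N^{i-1/5}$ if $i\le m-2$. The analogous bound holds for $\bar a-a_0$. Together with \eqref{b}, this shows that both types satisfy
\begin{equation}\label{H}
|a|\la\N^{-1},\qquad|q_x|\la\N,\qquad\Big|a_x-\sum_{\mathcal S}\Sigma_n\Big|+\Big|q-\sum_{\mathcal S}\Sigma_n\Big|\lesssim1,
\end{equation}
and that
\begin{equation}\label{H2}
\|\N(\bar a-a_0)\|+\Big\|\bar a_x-\sum_{n\le J}\Sigma_n\Big\|\lesssim1 .
\end{equation}

\begin{proposition}\label{energy}
Let $\|\cdot\|_*$ be the norm of some $X_i$ for type I, or of a chain with $\bar m\le1$ for type II. Let $\mathcal S'\subset\mathcal S$ and $\mathsf K=\sum_{\mathcal S'}1_{I_n}(t)K_n$. The forward Cauchy problem for
\[
(\partial_t+\D+a\partial_x+q+\mathsf K)w=F
\]
has a unique solution, and
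\[
\|w(t)\|_*\lesssim\Gamma(t,t_0)\|w(t_0)\|_*+\int_{t_0}^t\Gamma(t,\tau)\|F(\tau)\|_*\,d\tau,\qquad
\Gamma(t,\tau)=\exp\int_\tau^t\sum_{\mathcal S\setminus\mathcal S'}1_{I_n}|\mu_n| .
\]
\end{proposition}

\begin{proof}
For fixed $J$, the coefficient $a$ is Lipschitz in $x$ and $q$ is bounded, so solutions in $L^2$ are unique. By approximation and weak limits we may take $r,\tilde r,F,w(t_0)$ smooth and compactly supported in $x$. Existence is then standard, and it remains to prove the estimate.

Denote the chain by $W_j$, and let $z=W_j\partial^jw$ and $g=-W_j'/W_j$. We claim that
\begin{equation}\label{z}
z_t+\D z+2g|\partial_x|z+az_x+(q+ja_x)z+1_{j=0}\mathsf Kz=O_{L^2}(\|w\|_*+\|F\|_*).
\end{equation}
Lemma \ref{conj} handles $\D$. For $j=0$ we have $\|W_0K_nW_0^{-1}-K_n\|\la1/N_n$. For $j\ge1$ we have $\|W_j\partial^jK_nw\|\la N_n^{-\delta}\|W_0w\|$.

The remaining terms are $agz$, which is bounded by $|z|$, and those of the form $W_j\,\partial^{i+1}a\,\partial^{j-i}w$ with $1\le i<j$ or $W_j\,\partial^iq\,\partial^{j-i}w$ with $1\le i\le j$. A coefficient of size $\tO(\N^i)$ is acceptable, because $\N^iW_j\lesssim\N^{-\delta}W_{j-i}$. This leaves only the terms $l\in\{m-1,m\}$ in \eqref{coef}, for which $l\le j$ and $j-i\le2$. By \eqref{sob} applied to $w$, their contribution is $\lesssim\|r\|_X\|w\|_*$. This proves \eqref{z}.

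Let $Q=\sum_{\mathcal S}Q_n$ and $\mathcal E_j(z)=\|z\|^2-2(2j+1)\langle Qz,z\rangle\sim\|z\|^2$. By \eqref{H},
\[
\tfrac12a_x-q-ja_x=-\tfrac{2j+1}2\sum_{\mathcal S}\Sigma_n+O(1).
\]
Lemma \ref{conj} and the definition of a chain give $\langle g|\partial_x|z,z\rangle\ge-C\|w\|_*^2$. Next, $\langle Qz,z_t+\D z\rangle$ is $O(\|w\|_*^2+\|w\|_*\|F\|_*)$. To see this, use \eqref{z}, move the derivatives onto $Qz$, and apply \eqref{Q} and \eqref{H}. Lemma \ref{nf} now yields
\[
\tfrac12\dot{\mathcal E}_j\le(2j+1)\sum_{\mathcal S}\langle K_nz,z\rangle-1_{j=0}\langle\mathsf Kz,z\rangle+C\|w\|_*(\|w\|_*+\|F\|_*).
\]

For $j\ge1$, one integration by parts gives $\|K_nz\|\la N_n^{-\delta}\|w\|_*$, which is summable. Let $j=0$. The $K_n$ act on disjoint sets, and $\|K_n\|\le3$ outside $I_n$. For $t\in I_n$ the $n$-th term cancels if $n\in\mathcal S'$. Otherwise let $z'$ be the restriction of $z$ to packet $n$. By \eqref{Q} and symmetry, $\|Qz'\|\lesssim N_n^{-\delta/8}\|z\|$. Since $\mathcal E_0(z-z')\ge0$, it follows that
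\[
\|z'\|^2\le\mathcal E_0(z)+CN_n^{-\delta/8}\|z\|^2 .
\]
Then \eqref{K} gives $\langle K_nz,z\rangle\le|\mu_n|\mathcal E_0(z)+C\|z\|^2$. Gronwall's inequality for $\sum_j\mathcal E_j$ finishes the proof.
\end{proof}

\subsection{A right inverse}
The error $\Ea$ would itself be amplified by the factors $G_n$. We prevent this by a suitable choice of initial data. Put $\mathsf K_0=\sum_{n\le J}1_{I_n}K_n$.

\begin{proposition}\label{right}
The operator $\LL_r$ has a linear right inverse $\mathcal R_r\colon L^\infty X_2\to L^\infty X_1$ of norm $O(1)$.
\end{proposition}

\begin{proof}
Let $\|F\|_{L^\infty X_2}\le1$, and solve $(\LL_r+\mathsf K_0)w_0=F$ with $w_0(0)=0$. By Proposition \ref{energy}, $\|w_0\|_{L^\infty X_2}\lesssim1$. Thus the $L^2$ norm of $w_0$ on packet $n$ is $\lesssim\varrho_n:=N^{-\delta}/W_0(x_n)$.

By the definition of $K_n$, we have $1_{I_n}K_nw_0=2\Re(F_ne^{i\theta})$ with $\|F_n\|_{H^j}\la L^{2j/5}\varrho_n$. Let $Z^n$ be the image of $F_n$ under the map of Lemma \ref{param}, and set
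\[
\mathcal PF=w_0+\sum_n\W_n[Z^n,0].
\]
The $n$-th term has $(n)$-norm $\la\varrho_n$, so $\|\mathcal PF\|_{L^\infty X_1}\lesssim1$ by \eqref{loc}.

By \eqref{lift}, $\LL_r\mathcal PF=F+\sum_ne_n$, where $e_n$ has three parts. Their $(n)$-norms are bounded as follows.
\begin{itemize}
\item The part coming from $\A Z^n-F_n$ is $\la(\beta+L^{-1/10})\varrho_n$.
\item The error in \eqref{lift} is $\la L^{m+5}N^{-1}\varrho_n$.
\item The part $(a-a_0)\W_x+(q-\partial_xa_0)\W$ is $\la L^{m+2}N^{-3/4}\varrho_n$. Here we use \eqref{coef} in $L^2$ and put the derivatives of $\W$ in $L^\infty$.
\end{itemize}
Hence $\sum_n\|e_n\|_{X_2}\lesssim\sum_n\ell_n^C\beta_n$, which is small. We take $\mathcal R_r=\mathcal P(\LL_r\mathcal P)^{-1}$.
\end{proof}

\section{The Cauchy problem for \eqref{gbo}: the case $p<3$}

\subsection{The cascade}
Let $Z_n$ be given by Lemma \ref{amp}, and write $\W_n=\W_n[Z_n,h_n]$. By that lemma, \eqref{lift} and \eqref{coef},
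\begin{equation}\label{W}
\W_n(0)=0,\quad\|\W_n\|\la L^{1/2}R,\quad\|\W_n(t_n)\|\ge\beta^2L^{1/2}G,\quad\|\LL\W_n+h_n\Sigma_n\|\la R .
\end{equation}
Given $0<\sigma_1\le G_1^{-2}$, define $\sigma_n$ and $S_n$ by
\[
\sigma_n=-\frac6\pi\,x_{n+1}^{-4}\,\big(\eps^k\beta^2LG\varsigma\big)_{n+1}\,\sigma_{n+1},\qquad S_n=|\sigma_n|L_n^{1/2}G_n .
\]
These numbers do not depend on $J$, $r$ or $\tilde r$. By \eqref{R}, $G_n$ exceeds any fixed power of $N_n$. Hence
\begin{equation}\label{S}
S_{n+1}\le G_n^{-1/2}S_n,\qquad S_n\le e^{-c\ell_n^2}.
\end{equation}
We start the cascade with the force $F^J=-\sigma_J1_{[0,t_J]}h_J\Sigma_J$, which vanishes as $J\to\infty$.

\begin{proposition}\label{casc}
Let $\LL w=F^J$ and $w(0)=0$. For $1\le n\le J$,
\begin{equation}\label{ind}
\|w-\sigma_n\W_n\|\le\beta_n^3S_n\qquad\text{on }[0,t_n].
\end{equation}
\end{proposition}

\begin{proof}
For $n=J$, Proposition \ref{energy} and \eqref{W} bound the left side by $\tO(L_J^{-1/2}S_J)$. Now let $n<J$, and assume \eqref{ind} for all larger indices. Primes refer to the index $n+1$. Put $D=x_{n+1}$, $\alpha=2-\gamma k/4>7/4$ and $\mathsf K=\sum_{l>n}1_{I_l}K_l$. The definition of $\sigma_n$ gives
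\begin{equation}\label{sig}
D^{-4}S'/N'\le\beta'|\sigma_n| .
\end{equation}
Split $w=w^\flat+w^\sharp$, where both terms vanish at $t=0$ and
\[
(\LL^\flat+\mathsf K)w^\flat=\mathsf Kw+F^J,\qquad(\LL+\mathsf K)w^\sharp=F^\sharp:=-\partial_x\big((1-\chi^\flat)\bar aw^\flat\big).
\]

\emph{Step 1: size of $w^\flat$.} Let $\mathsf w$ be a smooth nonincreasing weight which equals $1$ for $x\ge0$, is constant for $x\le-D/10$, and behaves like $\langle x/N'\rangle^\alpha$ in between. Apply Proposition \ref{energy} to $w^\flat$ with the chain $W_0=\mathsf w(\cdot-0.7D)$, $W_1=\N^{-1-\delta}W_0$. Here $\Gamma=1$. By the induction hypothesis and \eqref{S}, the source has norm $\lesssim\sum_{l>n}\ell_l^CS_l\la S'$. So on $[0,1]$,
\begin{equation}\label{flat}
\|w^\flat\|\la S',\qquad\|w^\flat\|_{H^1(x\le0.6D)}+\|F^\sharp\|\le N'^4D^{-\alpha}S' .
\end{equation}
Proposition \ref{energy} with weight $1$ then gives $\|w^\sharp\|\le D^{-5/3}S'$ on $[0,t']$.

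Thus $\LL^\flat w^\flat=F_0$, where $F_0=\mathsf Kw^\sharp+F^J$ is supported in $\{x\ge D/2,\ t\le t'\}$ and
\begin{equation}\label{F0}
\|(D/x)F_0\|\la D^{-5/3}S' .
\end{equation}
Moreover,
\begin{equation}\label{near}
\|w^\flat-\sigma'\W'\|\lesssim\beta'^3S'\qquad\text{on }[0,1].
\end{equation}
On $[0,t']$ this follows from \eqref{ind}. For $t\ge t'$ it follows from \eqref{W} and Proposition \ref{energy} for $\LL^\flat$, where again $\Gamma=1$.

\emph{Step 2: the flux.} Let $\psi(x)$ be supported in $x\ge0.4D$, with $|\partial^j\psi|\lesssim D^4x^{-4-j}$. We claim that for every $t$,
\begin{equation}\label{flux}
\int\psi\,\bar a\,w^\flat dx=-\frac\pi6D^4\sigma_n\big(\psi(D)\,\omega'(t)+\tO(\beta')\big).
\end{equation}
By \eqref{sig}, errors of size $\tO(S'/N')$ are allowed. Write
\[
\bar a=(\bar a-a_0)+f'(b)+(a_0-f'(b)).
\]
The first term gives an allowed error, by \eqref{H2}. For the second, put $\tilde\psi=\psi f'(b)$. By \eqref{b}, $\|\tilde\psi_x\|_{H^1}\la1/N'$. Using \eqref{flat} and \eqref{F0}, we get
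\[
\frac d{dt}\langle w^\flat,\tilde\psi\rangle=\langle w^\flat,\D\tilde\psi+\chi^\flat\bar a\tilde\psi_x\rangle+\langle F_0,\tilde\psi\rangle=\tO(S'/N').
\]

The third term is supported in the packets. Its $L^2$ norm on packet $l$ is $\lesssim\ell_l^CL_l^{1/2}/N_l$, so the packets $l>n+1$ give an allowed error. On packet $n+1$, dropping the primes, it equals $\eps^k[f'(v)-f'(B)+\tO(L/N)]$. Replace $\psi$ by $\psi(D)$, and use \eqref{near} to replace $w^\flat$ by $2\sigma\Re(Ze^{i\theta})$. The cost is $\tO(\eps^kL^{1/2}\beta^3S)$, which is the error term in \eqref{flux}. Nonzero harmonics in $\theta$ gain $1/N$ after an integration by parts. The zero harmonic contributes
\[
2\sigma\eps^k\psi(D)\int\Phi_{\rho B}\Re(\bar AZ)\,dy .
\]
Now Lemma \ref{amp}(iii) proves \eqref{flux}.

\emph{Step 3: the tail.} For $x\le0.3D$ and $i=0,1$, Duhamel's formula reads
\[
\partial_x^iw^\flat(t,x)=\int_0^t\!\!\int\Big[-\partial_x^{i+1}\mathcal U(t-\tau,x-x')\,\chi^\flat\bar aw^\flat+\partial_x^i\mathcal U(t-\tau,x-x')\,F_0\Big]dx'd\tau .
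\]
By Lemma \ref{kernel} and \eqref{F0}, the second term is $\la D^{-25/6}(D+|x|)^{-i}S'$. This is negligible by \eqref{sig}. In the first term apply \eqref{flux} with
\[
\psi(x')=D^4(D+|x|)^i\chi^\flat(x')\,\partial_x^{i+1}\mathcal U(t-\tau,x-x').
\]
If $i=0$ and $|x|\le D^{1/2}$, then $\psi(D)=\frac6\pi(t-\tau)+O(D^{-1/2})$. Since $\beta'=\beta_n^4$, we obtain
\begin{equation}\label{tail}
\begin{aligned}
w^\flat&=\sigma_n\big(h_n(t)+\tO(\beta_n^4)\big)&&\text{for }|x|\le D^{1/2},\\
|w^\flat|+(D+|x|)|w^\flat_x|&\la|\sigma_n|&&\text{for }x\le0.3D .
\end{aligned}
\end{equation}

\emph{Step 4: amplification.} Write $F^\sharp=-\sigma_nh_n\Sigma_n+F_1+F_2$, with $F_2=1_{x>0.3D}F^\sharp$. Packet $n$ lies in $|x|\le D^{1/2}$, and $\sum_{l<n}\|\Sigma_l\|\la L_n^{1/8}$. Hence \eqref{H2} and \eqref{tail} give
\[
\|F_1\|\la|\sigma_n|\beta_n^4L_n^{1/2}.
\]
On $[0.3D,0.5D]$ we have $b\lesssim D^{-\gamma}$, and so $|\bar a|+|\bar a_x|\la N'D^{-\gamma k}$. By \eqref{flat}, $\|F_2\|\le N'^6D^{-\alpha-\gamma k}S'$.

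Let $W=\mathsf w(\cdot-0.3D)/\sup\mathsf w$. This weight equals $1$ on packet $n$. For $P$ large, \eqref{sig} gives
\[
\|WF_2\|\lesssim N'^8D^{-4-\gamma k/2}S'\le|\sigma_n| .
\]
By \eqref{W}, the function $e=w^\sharp-\sigma_n\W_n$ vanishes at $t=0$ and satisfies
\[
(\LL+\mathsf K)e=F_1+F_2+\tO_{L^2}(|\sigma_n|R_n).
\]
On $[0,t_n]$ we have $\Gamma(t,\tau)\sim R_n(t)/R_n(\tau)$, so Proposition \ref{energy} yields $\|We\|\la\beta_n^4S_n$.

Finally, add $1_{I_n}K_ne$ to both sides of the equation, and note that $\|K_ne\|\la\|We\|$. Proposition \ref{energy} with weight $1$ and $\Gamma=1$ gives $\|e\|\la\beta_n^4S_n+S'$. Since $w-\sigma_n\W_n=e+w^\flat$, the bounds \eqref{S} and \eqref{flat} imply \eqref{ind}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $J$. Let $\mathcal B$ be the set of $r\in C([0,1]\colon L^2)$ with $\|r\|_{L^\infty X}\le1$ and $\|r_t\|_{L^\infty L^2}\le C_J$, where $C_J$ is large. This set is convex and compact.

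\emph{The reference solution.} By \eqref{err} and Proposition \ref{right}, the map $r\mapsto-\mathcal R_r\Ea$ sends $\mathcal B$ to itself. The time derivative is bounded by means of the equation. The map is also continuous. Indeed, if $r^i\to r$, the coefficients converge locally uniformly. Any weak-$*$ limit points of the functions constructed in Proposition \ref{right} then satisfy the equations corresponding to $r$, and these determine them uniquely. Schauder's theorem gives a fixed point $r$, with $\|r\|_{L^\infty X_1}\lesssim N_1^{-1/5}$. Thus $u^J=\ua+r$ solves the equation in \eqref{gbo}.

\emph{The perturbed solutions.} Fix $\sigma=\sigma_1$. Given $\tilde r\in\mathcal B$, let $w$ be as in Proposition \ref{casc} for the pair $(r,\tilde r)$, and solve
\[
(\LL_{\tilde r}+\mathsf K_0)r^*=-\Ea+F^J+\mathsf K_0(r+w),\qquad r^*(0)=r(0).
\]
We have $\|\mathsf K_0r\|_X\lesssim\|r\|_{X_1}$. By \eqref{ind}, $\|K_nw\|_X\le N_n^CS_n$ on $I_n$. Also $\|F^J\|_X\le N_J^CS_J$. By \eqref{S} and Proposition \ref{energy}, the map $\tilde r\mapsto r^*$ sends $\mathcal B$ to itself. It is continuous for the same reason as before, so it has a fixed point $\tilde r$.

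At this fixed point, $\LL_{\tilde r}\tilde r-\LL_rr=\LL(\tilde r-r)$. Hence $\tilde r-r$ and $w$ both solve
\[
(\LL+\mathsf K_0)z=F^J+\mathsf K_0w,\qquad z(0)=0,
\]
and they coincide. Therefore $u^J_\sigma=\ua+\tilde r=u^J+w$ satisfies
\[
(\partial_t+\D)u^J_\sigma+f(u^J_\sigma)_x=F^J,\qquad u^J_\sigma(0)=u^J(0).
\]

\emph{The limit $J\to\infty$.} The background and the packets give
\[
\|\ua\|_{H^{s_1}}\lesssim\sum_n\ell_n^C\eps_n\big(N_n^{1/2+\delta}+N_n^{s_1+\delta}\big)\lesssim N_1^{-c}.
\]
Since $W_j\gtrsim\N^{s_1+1/2-j}$, interpolation on unit intervals gives $\|z\|_{H^{s_1}}\lesssim N_1^{-1/2}\|z\|_X$. Thus $u^J$ and $u^J_\sigma$ are $O(N_1^{-c})$ in $L^\infty H^{s_1}$, and their time derivatives are bounded in $L^\infty H^{-2}$.

By \eqref{sob} these functions lie between $b/2$ and $2b$. They are therefore dominated by $2\sum_{n\ge1}\varpi_n\in L^2$, and they are bounded away from zero on compact sets. They are also bounded in $L^\infty H^m_{\rm loc}$. All these bounds are uniform in $J$.

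Take $\sigma=2^{-i}G_1^{-2}$, $i\ge0$. Along a diagonal subsequence, $u^J\to u$ and $u^J_\sigma\to u_\sigma$ in $C([0,1]\colon H^s)$ for all these $\sigma$. Since $F^J\to0$ in $L^\infty H^1$, the limits solve \eqref{gbo} with the same datum $u_0$, and $\|u_0\|_{H^s}\lesssim N_1^{-c}$. They are positive. They belong to $C([0,1]\colon L^2\cap H^{m-1}_{\rm loc})$, so they are classical solutions.

The mass and energy of $u_\sigma^J\in L^\infty H^m$ vary by $O(\|F^J\|_{L^\infty H^1})$. Hence $u_\sigma$ conserves both. Finally, \eqref{W} and \eqref{ind} give
\[
\|(u_\sigma-u-\sigma_n\W_n)(t_n)\|\le\beta_n\|\sigma_n\W_n(t_n)\|\qquad(n\ge1).
\]
As $\sigma_n$ is proportional to $\sigma$, the functions $u_\sigma(t_n)$ are pairwise distinct. \qed

\subsection{Proof of Corollary \ref{cor}}
The function $U^J=u^J_\sigma(t_J+\cdot)$ solves the unforced equation on $[0,1/2]$. It is positive, lies in $L^\infty H^m$, and satisfies $|U^J_x|\le C_JU^J$. Let $V\in C([0,T]\colon H^{1/2})$ be a mass-conserving solution with the same datum, and put $z=V-U^J$. Differentiating $\langle V,U^J\rangle$ gives
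\[
\frac12\frac d{dt}\|z\|^2=-\int U^J_x\big[f(V)-f(U^J)-f'(U^J)z\big]dx .
\]
The bracket is $O((U^J)^{p-2}z^2)$ if $p<2$, and $O(z^2+|z|^p)$ if $p>2$. In the second case we use $\int|z|^p\lesssim\|z\|^2\|z\|_{H^{1/2}}^{p-2}$. Gronwall's inequality gives $V=U^J$ in both cases.

So any map as in the statement sends $U^J(0)$ to $U^J$ on $[0,\min(T,1/2)]$. Along the subsequence, $U^J(0)\to u_0$ in $H^s$ and $U^J\to u_\sigma$. Two different values of $\sigma$ show that the map is discontinuous at $u_0$. \qed

\section{The Cauchy problem for \eqref{gbo}: the case $p>3$}

\begin{proof}[Proof of Proposition \ref{wp}]
Now $k>2$. On the time interval $[0,1]$, let
\[
\|u\|_Y=\|u\|_{C_tH^{1/2}}+\|u_x\|_{L^\infty_xL^2_t}+\|u\|_{L^k_xL^\infty_t}.
\]
We use the following estimates from \cite{KPV1,KPV2,KPV3}. The group $e^{-t\D}$ maps $H^{1/2+}$ to $L^2_xL^\infty_t$ and $H^{1/4}$ to $L^4_xL^\infty_t$. Moreover, with $\mathcal IF=\int_0^te^{-(t-\tau)\D}F\,d\tau$,
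\[
\|\partial_xe^{-t\D}u_0\|_{L^\infty_xL^2_t}\lesssim\|u_0\|_{\dot H^{1/2}},\qquad
\|\mathcal IF\|_{C_t\dot H^{1/2}}+\|\partial_x\mathcal IF\|_{L^\infty_xL^2_t}\lesssim\|F\|_{L^1_xL^2_t}.
\]
Interpolating the maximal estimates with each other and with Sobolev's inequality gives $\|e^{-t\D}u_0\|_Y\lesssim\|u_0\|_{H^{1/2}}$.

By Bernstein's inequality at low frequency, $\dot H^{1/2}$ may be replaced by $H^{1/2}$ in the bound for $\mathcal IF$. Hence the non-retarded integral maps $L^1_xL^2_t$ to $L^k_xL^\infty_t$. The Christ--Kiselev lemma with reversed norms \cite[Theorem B]{BP1} transfers such a bound to the retarded integral when both source exponents are smaller than both target exponents. This holds because $k>2$. Thus $\|\mathcal IF\|_Y\lesssim\|F\|_{L^1_xL^2_t}$.

By H\"older's inequality,
\[
\|f(u)_x-f(v)_x\|_{L^1_xL^2_t}\lesssim(\|u\|_Y+\|v\|_Y)^k\|u-v\|_Y .
\]
So $u\mapsto e^{-t\D}u_0-\mathcal I(f(u)_x)$ is a contraction on a small ball of $Y$, and its fixed point is a Lipschitz function of $u_0$.
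\end{proof}

\end{document}
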